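\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{conj*}{Conjecture A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\II}{\mathcal I}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On stable solutions of nonlocal systems with jump processes of finite variance: the critical dimension is ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded stable solutions of the symmetric orientable system
$$L_i(u_i)=H_i(u_1,\cdots,u_m)\quad\text{in }\RR^n,$$
where each $-L_i$ generates a symmetric L\'evy process of finite variance and the symbol of $L_i$ grows at least like a positive power. The jump kernels may be anisotropic, merely measurable, or singular measures. For $m\ge2$ we ask that the covariances be asymptotically proportional. We prove that $u$ is constant when $n\le10$ and each $H_i(u)$ has a sign. For every rotation invariant operator of this class, the statement fails in all dimensions $n\ge11$. For scalar equations we also treat sign-changing nonlinearities, including all real-analytic ones: if $n\le10$, every nonconstant bounded stable solution has translates converging to a one-dimensional layer. This gives the nonlocal counterpart of Dancer's conjecture for all unbalanced analytic nonlinearities. The operators have no scaling law and no extension problem is used. Instead, we derive from a nonlocal Poincar\'e inequality that the gradient of the solution carries little energy at short wavelengths.
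\end{abstract}

\maketitle

\section{Introduction and main results}

By the central limit theorem, a symmetric jump process of finite variance looks like a Brownian motion from far away. One may ask whether the Liouville theorems for stable solutions of $-\Delta u=H(u)$ are equally universal. This is not a matter of rescaling. An entire solution can oscillate at the length of a single jump, and at that length the generator bears no resemblance to the Laplacian. In this article we answer the question for the system
\begin{equation}\label{main}
L_i(u_i)=H_i(u)\quad\text{in }\RR^n,\qquad 1\le i\le m,
\end{equation}
where $H\in C^1(\RR^m;\RR^m)$ and
\begin{equation}\label{Li}
L_iv(x)=-\tr(a_iD^2v(x))+\frac12\int_{\RR^n}[2v(x)-v(x+z)-v(x-z)]\,\mu_i(dz).
\end{equation}
Here $a_i\ge0$ is a symmetric matrix, possibly zero, and $\mu_i$ is an even nonnegative measure on $\RR^n\setminus\{0\}$. Solutions are bounded functions satisfying \eqref{main} in the sense of distributions. Throughout the article we assume that
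\begin{equation}\label{L1}
\int_{\RR^n}|z|^2\,\mu_i(dz)<\infty
\end{equation}
and that, for some $c,\alpha>0$, the symbol of $L_i$ satisfies
\begin{equation}\label{L2}
\psi_i(\xi):=a_i\xi\cdot\xi+\int_{\RR^n}(1-\cos(\xi\cdot z))\,\mu_i(dz)\ge c|\xi|^\alpha\quad\text{for large }|\xi|.
\end{equation}

The main examples are the kernels of Fazly and Gui \cite{fg}; see also \cite{bbg,hrsv}. There $a_i=0$ and $\mu_i=J_i(z)dz$, where $J_i$ is measurable and comparable to $|z|^{-n-\alpha_i}$ near the origin, $0<\alpha_i<2$. Away from the origin the kernel either has finite range or decays, in the sense that $\int_{r<|z|<2r}J_i\le Cr^{-\theta_i}$. Any $\theta_i>2$ is allowed here. Other examples are sums of one-dimensional operators of this kind acting along the coordinate axes, and the Laplacian plus an arbitrary symmetric jump part of finite variance.

We denote the truncated covariance matrices by
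$$A_i(r):=a_i+\frac12\int_{|z|\le r}z\otimes z\,\mu_i(dz),\qquad A_i:=A_i(\infty).$$
Since $\psi_i(\xi)\le A_i\xi\cdot\xi$, the matrix $A_i$ is positive definite.

\begin{dfn}
A solution $u$ of \eqref{main} is stable if, for all $\zeta\in C_c^\infty(\RR^n;\RR^m)$,
\begin{equation}\label{stab}
\sum_{i,j=1}^m\int_{\RR^n}\partial_jH_i(u)\zeta_i\zeta_j\,dx\le\sum_{i=1}^m\int_{\RR^n}\zeta_iL_i\zeta_i\,dx.
\end{equation}
\end{dfn}

\subsection{Scalar equations: $m=1$}
In this case we write \eqref{main} as
\begin{equation}\label{scalar}
Lu=f(u)\quad\text{in }\RR^n.
\end{equation}
The classification of stable solutions grew out of De Giorgi's conjecture for the Allen--Cahn equation. We refer to \cite{gg,ac} for dimensions two and three, and to the recent preprints \cite{cffs,llw,oai} for higher dimensions. For a general nonlinearity, Dancer \cite{dan} proposed the following.

\begin{conj*}
In low dimensions, every bounded stable solution of $-\Delta u=f(u)$ in $\RR^n$ is constant or one-dimensional.
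\end{conj*}

For $f\ge0$, Dupaigne and Farina showed that such solutions are constant, first for $n\le4$ in \cite{df1} and then for $n\le10$ in \cite{df2}. The second result is optimal, and it rests on the estimates of Cabr\'e, Figalli, Ros-Oton and Serra \cite{cfrs}; see also \cite{cc,pzz}. For sign-changing $f$, Liu, Wang, Wei and Wu \cite{lwww} proved that bounded stable solutions are constant if there is no one-dimensional stable profile and the zeros of $f$ satisfy a nondegeneracy condition. Further results for sign-changing $f$ are given in \cite{hzz}.

For the fractional Laplacian, which has infinite variance, the critical dimension depends on the order; see \cite{ro,csp} and the recent work of Xiao \cite{xiao}. That operator is scale invariant and has an extension problem. For kernels of finite range or with decays, Fazly and Gui \cite{fg} proved that bounded solutions with $f(u)\ge0$ are constant when $n\le2$, with no stability assumption. One-dimensional symmetry of stable solutions in the plane is proved in \cite{hrsv,fg}. We know of no Liouville theorem for these kernels and general $f\ge0$ in higher dimensions. Our first result reaches dimension ten.

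\begin{thm}\label{thmA}
Let $n\le10$ and let $f\in C^1(\RR)$ be nonnegative. Then every bounded stable solution of \eqref{scalar} is constant.
\end{thm}

Neither convexity nor monotonicity of $f$ is assumed. The borderline dimension $n=10$ is included under \eqref{L1} alone, so no rate of convergence in the central limit theorem is needed. The dimension cannot be improved.

\begin{thm}\label{thmC}
Let $n\ge11$ and let $L$ be rotation invariant. Then there is a nonnegative $f\in C^1(\RR)$ for which \eqref{scalar} has a nonconstant, smooth, bounded stable solution.
\end{thm}

When $f$ changes sign, \eqref{scalar} may have a \emph{layer}, that is, a nonconstant bounded solution $g(e\cdot x)$ with $g$ monotone. We show that layers are the only obstruction to the Liouville property for the following class of nonlinearities.

\begin{dfn}\label{adm}
A function $f\in C^1(\RR)$ is admissible on a compact interval $I$ if $I$ can be divided, at finitely many points where $f\ne0$, into closed intervals $I_j$, on each of which one of the following holds:
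\begin{enumerate}
\item[(a)] there is $t_j\in\RR$ such that $(t-t_j)f(t)\le0$ on $I_j$;
\item[(b)] there is $t_j\in I_j$ such that $f(t_j)=0$ and $0<\frac{f(t)}{t-t_j}\le Cf'(t)$ on $I_j\setminus\{t_j\}$.
\end{enumerate}
\end{dfn}

Condition (a) holds whenever $f$ has a sign on $I_j$. Near a zero at which an analytic function behaves like $c(t-t_j)^k$, condition (b) holds if $k$ is odd and $c>0$, and (a) holds otherwise. Hence real-analytic functions are admissible on every compact interval. So are the usual monostable and ignition nonlinearities.

\begin{thm}\label{thmB}
Let $n\le10$ and let $u$ be a nonconstant bounded stable solution of \eqref{scalar}, with $f$ admissible on $[\inf u,\sup u]$. Then a sequence of translates of $u$ converges in $C^1_{loc}$ to a layer. In particular, $f$ has two zeros $c_-<c_+$ in $[\inf u,\sup u]$ such that $\int_{c_-}^{c_+}f=0$.
\end{thm}

\begin{cor}
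Let $n\le10$. Let $f$ be real-analytic and unbalanced, in the sense that its integral between any two distinct zeros is nonzero. Then every bounded stable solution of \eqref{scalar} is constant.
\end{cor}

When layers exist, we do not prove that every stable solution is one-dimensional. That question is not addressed here.

\subsection{System of equations: $m\ge1$}
We use the structural notions of \cite{fgh,faz,fg}.

\begin{dfn}
System \eqref{main} is symmetric if $\partial_jH_i(u)=\partial_iH_j(u)$ for all $i,j$. It is orientable if there are signs $\tau_i\in\{-1,1\}$ such that $\tau_i\tau_j\partial_jH_i(u)\ge0$ in $\RR^n$ for all $i\ne j$.
\end{dfn}

For symmetric systems, the pointwise notion of stability in \cite{fg} implies both orientability and \eqref{stab}; see \cite[Proposition 2.1]{fg}. For local symmetric systems, a Liouville theorem in dimensions $n\le4$ is given in \cite{faz}. We require that all components see the same geometry at large scales:
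\begin{equation}\label{L3}
\sum_{k=0}^\infty\big|\widehat A_i(2^k)-\widehat A_1(2^k)\big|<\infty\quad\text{for all }i,\qquad\text{where }\widehat A:=\frac{A}{\tr A}.
\end{equation}
This holds if the $L_i$ are multiples of one operator, and also if each $L_i$ is rotation invariant. For the kernels of \cite{fg} with $\theta_i>2$, it says exactly that the matrices $A_i$ are proportional. The orders $\alpha_i$ may differ.

\begin{thm}\label{thmS}
Let $n\le10$ and assume \eqref{L3}. Let $u$ be a bounded stable solution of a symmetric orientable system \eqref{main}. If none of the functions $H_i(u)$ changes sign in $\RR^n$, then $u$ is constant.
\end{thm}

Theorem \ref{thmA} is the case $m=1$. Let us describe the proof and its sources. As in \cite{cfrs,df2}, we test \eqref{stab} with $\eta\,x\cdot\nabla u$, where $\eta$ behaves like $|x|^{1-n/2}$. For a nonlocal operator this produces products $\nabla u(x)\otimes\nabla u(x+z)$, and replacing $x+z$ by $x$ creates an error as large as the main term. The heart of the article is the estimate
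\begin{equation}\label{key}
\sup_{x_0}\int_{B_R(x_0)}|\nabla u(x+z)-\nabla u(x)|^2dx\le C\Big(\frac{|z|}R\Big)^{2\sigma}\sup_{x_0}\int_{B_R(x_0)}|\nabla u|^2dx,
\end{equation}
valid for some $\sigma>0$, all $R\ge1$ and all $|z|\le R$.

To prove \eqref{key}, we transfer stability to the resolvent of $L_i$, as in the Birman--Schwinger principle. This gives a version of the Poincar\'e inequality of \cite{fg} with an everywhere positive kernel; see \cite{sz,cf} for earlier forms of that inequality. It controls the curvature of the level sets of a mollification of $u$. We then use the Michael--Simon inequality on level sets, an idea of Cabr\'e \cite{cab}, together with a nonlocal flux bound through level sets modelled on the level set estimates of \cite{cfrs}. A truncation argument in the spirit of \cite{bm} completes the proof of \eqref{key}. Finally, we adapt the weight $\eta$ at each scale $r$ to the matrix $A_1(r)$. With this choice the errors over all dyadic scales are summable under \eqref{L1}.

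The Poincar\'e inequality is proved in Section \ref{secP}. Section \ref{secE} contains the energy estimates and is the only place where the sign or admissibility of the nonlinearity is used. In Section \ref{secG} we prove \eqref{key}. Theorems \ref{thmB} and \ref{thmS} are proved in Section \ref{secL}, and Theorem \ref{thmC} in Section \ref{secX}.

\section{A Poincar\'e inequality for the resolvent kernel}\label{secP}

In Sections \ref{secP}--\ref{secL}, $u$ is a bounded stable solution of a symmetric orientable system. Replacing $u_i$ by $\tau_iu_i$, we assume that $\partial_jH_i(u)\ge0$ for $i\ne j$. Constants may depend on the operators, on $H$ and on $u$, but never on the centre or the radius of a ball $B_R(x_0)$. We write
$$\delta_zg(x):=g(x+z)-g(x),\qquad\|g\|_R:=\sup_{x_0\in\RR^n}\|g\|_{L^2(B_R(x_0))}.$$
The norm $\|\cdot\|_R$ is translation invariant. We often use the inequalities
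$$\|k*g\|_R\le\|k\|_{L^1}\|g\|_R,\qquad\|\delta_zg\|_R\le|z|\,\|\nabla g\|_R,\qquad\|g\|_{2R}\le C\|g\|_R.$$
A \emph{standard cutoff} for $B_R(x_0)$ is $\chi(x)=\chi_0((x-x_0)/R)$, for a fixed $\chi_0\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$. We fix mollifiers $\rho_t=t^{-n}\rho(\cdot/t)$, where $\rho$ has integral one and is the square of a function in $C_c^\infty(B_1)$. Thus
\begin{equation}\label{rho}
|\nabla\rho_t|^2\le Ct^{-n-2}\rho_t.
\end{equation}

Fix $\kappa>0$ so large that the symmetric matrix $M:=\mathrm{Id}+\kappa^{-1}(\partial_jH_i(u))_{i,j}$ satisfies $M\ge\frac12\mathrm{Id}$ in $\RR^n$. Then $M_{ij}\ge0$ and $M_{ii}\ge\frac12$. Let $G_i$ be the convolution kernel of $\kappa(\kappa+L_i)^{-1}$.

\begin{lemma}\label{lemG}
Each $G_i$ is an even probability density with finite second moment, and it is bounded below by a positive constant on every ball. There is $\gamma\in(0,1)$ such that $\|\delta_yG_i\|_{L^1}\le C|y|^\gamma$.
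\end{lemma}

\begin{proof}
We drop the index. By the L\'evy--Khintchine formula, $e^{-t\psi}$ is the Fourier transform of an even probability measure $p_t$ with second moment $2t\tr A$. Moreover $G=\kappa\int_0^\infty e^{-\kappa t}p_t\,dt$. By \eqref{L2}, $p_t(z)$ is a smooth function for $t>0$, with $p_t(0)>0$ and $\|\nabla p_t\|_\infty\le Ct^{-N}$ for $t\le1$, where $N=(n+1)/\alpha$. If $p_1>0$ in $B_r$, then $p_k>0$ in $B_{kr}$ for each integer $k\geq1$. The lower bound follows by continuity in $(t,z)$.

Let $|y|\le1$ and $t\le1$. Using the gradient bound in $B_2$ and Chebyshev's inequality outside $B_2$, we get $\|\delta_yp_t\|_{L^1}\le C(t^{-N}|y|+t)$. The left-hand side is nonincreasing in $t$ and at most $2$. Splitting the integral defining $G$ at $t=|y|^{1/(N+1)}$ gives the last claim, with $\gamma=1/(N+1)$.
\end{proof}

Integrating the translates of \eqref{main} against $G_i$, we obtain
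\begin{equation}\label{res}
u_i=G_i*\big(u_i+\kappa^{-1}H_i(u)\big).
\end{equation}

\begin{lemma}\label{lemreg}
The gradient of $u$ is bounded and uniformly H\"older continuous, and
\begin{equation}\label{lin}
\nabla u_i=G_i*\sum_jM_{ij}\nabla u_j.
\end{equation}
Moreover, for $t\in(0,1]$ and $R>0$,
\begin{equation}\label{moll}
\|\nabla u-\rho_t*\nabla u\|_R\le Ct^\gamma\EE(R),\qquad\text{where }\ \EE(R):=\|\nabla u\|_R.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lemG} gives $\|G_i-\rho_t*G_i\|_{L^1}\le Ct^\gamma$. Hence \eqref{res} implies
$$\|\delta_yu\|_\infty\le Ct^{-1}|y|+Ct^\gamma\|\delta_yu\|_\infty.$$
Taking $t$ small, we see that $u$ is Lipschitz. Differentiating \eqref{res} gives \eqref{lin}. The other claims follow from \eqref{lin} and Lemma \ref{lemG}.
\end{proof}

Following \cite{fg}, we set
$$\cA_z(\nabla u_i)(x):=|\nabla u_i(x)||\nabla u_i(x+z)|-\nabla u_i(x)\cdot\nabla u_i(x+z)\ge0.$$
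If this vanishes for all $x$ and $z$, then all nonzero values of $\nabla u_i$ point in one direction, so $u_i$ is one-dimensional and monotone.

\begin{prop}\label{propP}
For every $\eta\in C_c^1(\RR^n)$,
\begin{equation}\label{poin}
\sum_i\iint\cA_z(\nabla u_i)\,\eta^2(x)G_i(z)\,dxdz\le C\sum_i\iint|\nabla u(x)||\nabla u(x+z)|\,(\delta_z\eta)^2G_i(z)\,dxdz.
\end{equation}
Consequently, for each $r>0$ there is $C_r$ such that, for all $R\ge1$ and $x_0\in\RR^n$,
\begin{equation}\label{gain}
\int_{B_R(x_0)}\int_{B_r}\cA_z(\nabla u_i)\,dzdx\le C_rR^{-2}\EE(R)^2.
\end{equation}
\end{prop}

\begin{proof}
For $g\in L^2(\RR^n;\RR^m)$ let $Gg=(G_i*g_i)_i$. By density, \eqref{stab} holds for all $\zeta$ with $\int(1+\psi_i)|\hat\zeta_i|^2<\infty$. Taking $\zeta=Gg$ gives
$$\int M(Gg)\cdot Gg\le\int g\cdot Gg.$$
If $g=M\xi$, the Cauchy--Schwarz inequality for $M$ therefore gives $\int g\cdot Gg\le(\int M\xi\cdot\xi)^{1/2}(\int g\cdot Gg)^{1/2}$. In other words,
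$$\int M\xi\cdot G(M\xi)\le\int M\xi\cdot\xi\qquad\text{for all }\xi\in L^2(\RR^n;\RR^m).$$
Choose $\xi_i=\eta|\nabla u_i|$ and put $P_i=\sum_jM_{ij}|\nabla u_j|$. Since $2\eta(x)\eta(x+z)=\eta^2(x)+\eta^2(x+z)-(\delta_z\eta)^2$, we find
$$\sum_i\int\eta^2P_i\,\big(G_i*P_i-|\nabla u_i|\big)\,dx\le\frac12\sum_i\iint P_i(x)P_i(x+z)(\delta_z\eta)^2G_i(z)\,dxdz.$$
The integrand on the left is nonnegative by \eqref{lin}. If $\nabla u_i(x)\ne0$ and $e$ is its direction, then \eqref{lin} gives, at $x$,
$$G_i*P_i-|\nabla u_i|=G_i*\sum_jM_{ij}\big(|\nabla u_j|-e\cdot\nabla u_j\big)\ge\tfrac12\,G_i*\big(|\nabla u_i|-e\cdot\nabla u_i\big).$$
Since $\frac12|\nabla u_i|\le P_i\le C|\nabla u|$, this proves \eqref{poin}.

Now let $\eta$ be a standard cutoff. Then $|\delta_z\eta|\le C|z|/R$, and $\delta_z\eta$ is supported in two balls of radius $2R$. So the right-hand side of \eqref{poin} is at most $CR^{-2}\EE(R)^2$. The lower bound on $G_i$ yields \eqref{gain}.
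\end{proof}

\section{Energy estimates}\label{secE}

Set $\Phi(R):=R^{n/2-1}\EE(R)$. The hypotheses on the nonlinearity will enter only through the following two properties:
\begin{align}
&\int_{B_R(x_0)}|H(u)|\,dx\le C\Phi(R)\quad\text{for all }R\ge1\text{ and }x_0\in\RR^n,\label{F}\\
&u(R_k\,\cdot)\text{ converges to a constant in }L^2_{loc}\text{ for some sequence }R_k\to\infty.\label{B}
\end{align}

\subsection{Consequences of \eqref{F}}

\begin{lemma}\label{lemT}
Assume \eqref{F}. Let $v$ be one of the functions $u_i$, $\rho_t*u_i$ or $\delta_yu_i$, and let $T:\RR\to\RR$ be bounded and nondecreasing. Then, for $R\ge1$ and with $C$ independent of $t$ and $y$,
\begin{equation}\label{trunc}
\int_{B_R(x_0)}\int_{B_1}\delta_zv\;\delta_z(T(v))\,dzdx\le C\|T\|_\infty\Phi(R).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{res}, $v-G_i*v$ is the convolution of $H_i(u)$ with a measure of total variation at most $2/\kappa$. So it also satisfies the bound \eqref{F}. For a standard cutoff $\chi$,
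$$2\int\chi T(v)(v-G_i*v)\,dx=\iint\chi\,\delta_zv\,\delta_z(T(v))\,G_i(z)\,dxdz+\iint T(v(x+z))\,\delta_zv\,\delta_z\chi\,G_i(z)\,dxdz.$$
The left-hand side is at most $C\|T\|_\infty\Phi(R)$. So is the absolute value of the last term, because
\begin{equation}\label{cross}
\int|\delta_zv||\delta_z\chi|\,dx\le C|z|^2R^{n/2-1}\|\nabla v\|_R.
\end{equation}
The remaining integrand is nonnegative, and $G_i\ge c$ in $B_1$.
\end{proof}

For $v$ as in the lemma, let $\mathcal N_R(v)^2:=\sup_{x_0}\int_{B_R(x_0)}\int_{B_1}|\delta_zv|^2\,dzdx$. Since $\nabla\rho_t$ has mean zero, \eqref{moll} gives
\begin{equation}\label{interp}
\|\nabla v\|_R\le Ct^\gamma\EE(R)+Ct^{-n-1}\mathcal N_R(v)\qquad\text{for all }t\in(0,1].
\end{equation}

\begin{prop}\label{propE}
If \eqref{F} holds, then
\begin{equation}\label{energy}
\EE(R)^2\le CR^{n-2}\quad\text{for }R\ge1.
\end{equation}
If in addition $n\le3$, then $u$ is constant.
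\end{prop}

\begin{proof}
For a small fixed $t$, \eqref{interp} gives $\EE(R)\le C\sum_i\mathcal N_R(u_i)$. Apply \eqref{trunc} with $T$ equal to the identity on the range of $u_i$. We get $\EE(R)^2\le C\Phi(R)$, which is \eqref{energy}.

If $n\le3$, letting $R\to\infty$ in \eqref{gain} shows that each $u_i$ is one-dimensional. A nonconstant one-dimensional component would force $\EE(R)^2\ge cR^{n-1}$ for large $R$, contrary to \eqref{energy}.
\end{proof}

When \eqref{energy} holds, the family $\{u(R\,\cdot)\}_{R\ge1}$ is bounded in $H^1_{loc}$. We call its $L^2_{loc}$ limit points as $R\to\infty$ the \emph{blow-downs} of $u$. They belong to $H^1_{loc}$ and form a nonempty, compact, dilation invariant subset of $L^2_{loc}$. Property \eqref{B} says that one of them is constant.

\begin{lemma}\label{lemsuper}
Let $L$ be one of the operators $L_i$, with covariance $A$. Let $w$ be bounded, and suppose that $Lw\ge-b$ in distributions, where $R^{2-n}\int_{B_R}|b|\to0$ as $R\to\infty$. If $w(R_k\,\cdot)\to W$ in $L^2_{loc}$ with $R_k\to\infty$, then $W(\lambda\,\cdot)$ converges to a constant in $L^2_{loc}$ as $\lambda\to\infty$.
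\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty$ and $\varphi_R=\varphi(\cdot/R)$. By \eqref{L1} and dominated convergence, $R^2(L\varphi_R)(R\,\cdot)\to-\tr(AD^2\varphi)$ in $L^1(\RR^n)$. Hence $-\tr(AD^2W)\ge0$. After a linear change of variables, $W$ is bounded and superharmonic. Its averages over $B_\lambda(x)$ decrease to a limit $\ell$, which does not depend on $x$ because $W$ is bounded. Thus $W\ge\ell$, and the averages of $|W-\ell|$ over $B_\lambda$ tend to zero.
\end{proof}

\subsection{Nonlinearities with a sign}
If $w$ is bounded and Lipschitz and $\chi$ is a standard cutoff or its square, then \eqref{cross} and \eqref{L1} give
\begin{equation}\label{weak}
\Big|\int wL_i\chi\,dx\Big|=\Big|\int a_i\nabla w\cdot\nabla\chi\,dx+\frac12\iint\delta_zw\,\delta_z\chi\,dx\,\mu_i(dz)\Big|\le CR^{n/2-1}\|\nabla w\|_R.
\end{equation}

\begin{prop}\label{propsign}
If none of the functions $H_i(u)$ changes sign, then \eqref{F} and \eqref{B} hold.
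\end{prop}

\begin{proof}
Property \eqref{F} follows from \eqref{weak} with $w=u_i$. Let $U$ be a blow-down. By Lemma \ref{lemsuper}, applied to $u_i$ or $-u_i$ with $b=0$, the blow-downs $U(\lambda\,\cdot)$ converge to a constant. This constant is again a blow-down.
\end{proof}

\subsection{Sign-changing nonlinearities}
The first step of the next proof adapts the counting argument of \cite{lwww}.

\begin{prop}\label{propadm}
Let $m=1$ and let $f$ be admissible on $I=[\inf u,\sup u]$. Suppose that no sequence of translates of $u$ converges in $C^1_{loc}$ to a layer. Then \eqref{F} and \eqref{B} hold.
\end{prop}

\begin{proof}
We may assume that $u$ is not constant.

\noindent{\bf Step 1.} Let $S\subset I$ be a compact set on which $f\ne0$. We claim that
\begin{equation}\label{bad}
|\{u\in S\}\cap B_R(x_0)|\le C_SR^{-2}\EE(R)^2\quad\text{for }R\ge1.
\end{equation}
There are $r,c>0$ such that $\int_{B_r(x)}\int_{B_r}\cA_z(\nabla u)\,dzdy\ge c$ whenever $u(x)\in S$. Indeed, otherwise this fails with $r=k$ and $c=1/k$ at some points $x_k$. By Lemma \ref{lemreg}, a subsequence of $u(x_k+\cdot)$ converges in $C^1_{loc}$ to a solution $v$ with $\cA_z(\nabla v)\equiv0$. Since $f(v(0))\ne0$, the solution $v$ is not constant. It is therefore a layer, a contradiction. Integrating the lower bound in $x$ and using \eqref{gain} gives \eqref{bad}.

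Since $\EE(R)\le CR^{n/2}$, the right-hand side of \eqref{bad} is at most $C\min\{\Phi(R),R^{n-2}\}$.

\noindent{\bf Step 2.} Let $S_0$ be the open $d$-neighbourhood of the division points in Definition \ref{adm}, and let $S$ be their closed $2d$-neighbourhood. Take $d$ smaller than a quarter of the length of each $I_j$, and so small that $f\ne0$ on $S$. Set
$$b(x):=\mathbf 1_S(u(x))+\int|z|^2\int_0^1\mathbf 1_S(u(x+sz))\,ds\,\mu(dz).$$
By \eqref{bad} and \eqref{L1}, $\int_{B_R(x_0)}b\le CR^{-2}\EE(R)^2$. Let $\theta\in C^2(\RR)$ satisfy $\theta''\le K\mathbf 1_{S_0}$ on $I$, with $K\ge0$. We claim that
\begin{equation}\label{chain}
L\theta(u)\ge\theta'(u)f(u)-CKb.
\end{equation}
Computing with $\rho_t*u$ and letting $t\to0$, we get
$$L\theta(u)=\theta'(u)f(u)-\theta''(u)\,a\nabla u\cdot\nabla u-\int\big[\delta_z(\theta(u))-\theta'(u)\delta_zu\big]\,\mu(dz).$$
The bracket is nonpositive unless $u$ takes a value in $S_0$ on the segment $[x,x+z]$. In that case it is at most $CK\min\{|z|^2,1\}$, while $\int_0^1\mathbf 1_S(u(x+sz))\,ds\ge c\min\{1,|z|^{-1}\}$ because $u$ is Lipschitz. This proves \eqref{chain}.

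\noindent{\bf Step 3.} Choose smooth functions $0\le\beta_j\le1$ with $\beta_j=1$ on $I_j\setminus S_0$ and $\beta_j=0$ on $I\setminus I_j$. Let $\chi$ be a standard cutoff for $B_R(x_0)$. In view of \eqref{bad}, property \eqref{F} follows once we show, for each $j$, that
\begin{equation}\label{Fj}
\int\chi^2\beta_j^2(u)|f(u)|\,dx\le C\Phi(R).
\end{equation}

Suppose that $I_j$ is of type (a). We may assume that $t_j\notin I_j$ or $f(t_j)=0$. Apply \eqref{chain} with $\theta'(t)=\beta_j(t)(t_j-t)((t_j-t)^2+\epsilon^2)^{-1/2}$, for which $\theta''\le|\beta_j'|$. Letting $\epsilon\to0$ gives
\begin{equation}\label{thetaj}
L\theta_j(u)\ge\beta_j(u)|f(u)|-Cb,\qquad\text{where }\theta_j'(t)=\beta_j(t)\operatorname{sgn}(t_j-t).
\end{equation}
Testing with $\chi^2$ and using \eqref{weak}, we obtain \eqref{Fj}.

Suppose that $I_j$ is of type (b). From \eqref{chain} with $\theta'=\pm\beta_j^2$ and from \eqref{weak},
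$$\Big|\int\chi^2\beta_j^2(u)f(u)\,dx\Big|\le C\Phi(R).$$
Let $\bar u$ be the mean of $u$ over $B_{2R}(x_0)$. Assume that $\bar u\ge t_j$; the other case is symmetric. Where $u\in I_j$ and $f(u)<0$, we have $|f(u)|\le Cf'(u)|u-\bar u|$. Put $\zeta_1=\chi\beta_j(u)$ and $\zeta_2=(u-\bar u)\zeta_1$. Since $f'\ge0$ on $I_j$,
$$\int\chi^2\beta_j^2(u)|f(u)|\le C\Phi(R)+C\Big(\int f'(u)\zeta_1^2\Big)^{1/2}\Big(\int f'(u)\zeta_2^2\Big)^{1/2}.$$
Stability and the bound $\psi(\xi)\le C|\xi|^2$ give $\int f'(u)\zeta^2\le C\int|\nabla\zeta|^2$ for $\zeta\in H^1$. By Step 1, $\int|\nabla\zeta_1|^2\le CR^{n-2}$. By the classical Poincar\'e inequality, $\int|\nabla\zeta_2|^2\le C\EE(R)^2$. This gives \eqref{Fj}, and \eqref{F} is proved.

\noindent{\bf Step 4.} Now \eqref{energy} holds, so $\int_{B_R}b\le CR^{n-4}$. Let $U$ be a blow-down. By \eqref{bad}, $f(U)=0$ almost everywhere. The essential range of a function in $H^1_{loc}(\RR^n)$ is an interval, so $U$ takes its values in a single set $I_j\setminus S_0$.

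If $I_j$ is of type (b), then $U\equiv t_j$. If it is of type (a), let $U_1$ be a limit point of $U(\lambda\,\cdot)$ as $\lambda\to\infty$. It is a blow-down with values in $I_j\setminus S_0$. By \eqref{thetaj} and Lemma \ref{lemsuper}, $\theta_j(U_1)$ is constant, that is, $|U_1-t_j|$ is constant. So $U_1$ takes at most two values, and hence it is constant.
\end{proof}

\section{Gradient estimates at large scales}\label{secG}

In this section $n\ge4$ and \eqref{F} holds. We use the inequality of Michael and Simon \cite{ms} in its $L^2$ form. If $\Sigma\subset\RR^n$ is a smooth hypersurface with mean curvature $h$ and $\varphi\in C_c^1(\Sigma)$, then
\begin{equation}\label{MS}
\Big(\int_\Sigma|\varphi|^{2p}\Big)^{1/p}\le C(n)\int_\Sigma\big(|\nabla_T\varphi|^2+h^2\varphi^2\big),\qquad p=\frac{n-1}{n-3},
\end{equation}
where $\nabla_T$ is the tangential gradient. We first show that the energy cannot concentrate on small sets.

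\begin{prop}\label{propI}
There is $\nu>0$ such that, for every $R\ge1$ and every measurable set $D\subset B_R(x_0)$,
\begin{equation}\label{equi}
\|\nabla u\|_{L^2(D)}\le C\big(|D|/R^n\big)^\nu\EE(R).
\end{equation}
\end{prop}

\begin{proof}
Let $x_0=0$. Fix $i$ and $t\in(0,1]$, and put $w=\rho_t*u_i$ and $q=R^{-n/2}\EE(R)$. Thus $\Phi(R)=qR^{n-1}$. Below, $N$ denotes exponents depending only on $n$.

\noindent{\bf Step 1. Curvature of level sets.} At a point $x$ where $\nabla w\ne0$, let $e=\nabla w/|\nabla w|$, $\Pi=\mathrm{Id}-e\otimes e$ and $\mathcal S=|\Pi D^2w|$. If $\mathrm{II}$ is the second fundamental form of the level set through $x$, then
\begin{equation}\label{SZ}
\mathcal S^2=|\nabla w|^2|\mathrm{II}|^2+\big|\nabla_T|\nabla w|\big|^2.
\end{equation}
We have $\mathcal S(x)\le\int|\nabla\rho_t(x-y)||\Pi\nabla u_i(y)|\,dy$, and $|\Pi\xi|^2\le2|\xi|(|\xi|-e\cdot\xi)$ for every vector $\xi$. By \eqref{rho} and the Cauchy--Schwarz inequality,
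$$\mathcal S^2(x)\le Ct^{-n-2}\Big(\int_{B_1(x)}|\nabla u_i(y)|\,dy\Big)\big(\rho_t*|\nabla u_i|-|\nabla w|\big)(x).$$
For each $y$, the inequality $\nabla u_i(y)\cdot\nabla w(x)\le|\nabla u_i(y)||\nabla w(x)|$ gives
$$|\nabla u_i(y)|\big(\rho_t*|\nabla u_i|-|\nabla w|\big)(x)\le\int\rho_t(x-y-z)\,\cA_z(\nabla u_i)(y)\,dz.$$
Therefore $\mathcal S^2(x)\le Ct^{-N}\int_{B_1(x)}\int_{B_2}\cA_z(\nabla u_i)\,dzdy$. From \eqref{gain} we conclude that
\begin{equation}\label{curv}
\int_{B_{2R}\cap\{\nabla w\ne0\}}\big(\mathcal S^2+R^{-2}|\nabla w|^2\big)\,dx\le Ct^{-N}q^2R^{n-2}.
\end{equation}

\noindent{\bf Step 2. Flux through level sets.} Set
$$Q(x)=\int_{B_2(x)}|\nabla u_i|,\qquad\Omega=\{x\in B_R:\ |\nabla w(x)|>tQ(x)\}.$$
Let $\tau$ be a regular value of $w$ and $\Sigma_\tau=\{w=\tau\}$. We claim that
\begin{equation}\label{flux}
\int_{\Sigma_\tau\cap\Omega}|\nabla w|\le Ct^{-N}qR^{n-1}.
\end{equation}
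Let $x\in\Sigma_\tau\cap\Omega$, and write $\nabla w(x)=\ell e$ with $\ell>0$ and $|e|=1$. In $B_1(x)$ we have $|D^2w|\le Ct^{-n-1}Q(x)\le Ct^{-n-2}\ell$. So $|\nabla w-\ell e|\le\ell/4$ in $B_{2r}(x)$, where $r=c_0t^{n+2}$ and $c_0\le\frac12$ is a small constant. Hence $\Sigma_\tau\cap B_{2r}(x)$ is a graph of bounded slope, and
$$\int_{\Sigma_\tau\cap B_{2r}(x)}|\nabla w|\le C\ell r^{n-1}.$$
Moreover $\pm(w-\tau)\ge\ell r/5$ in $B_{r/8}(x\pm re/2)$. With $T=\mathbf 1_{(\tau,\infty)}$, this gives
$$\int_{B_r(x)}\int_{B_1}\delta_zw\;\delta_z(T(w))\,dzdy\ge c\,\ell r^{2n+1}.$$
Take a maximal disjoint family of balls $B_r(x)$ centred on $\Sigma_\tau\cap\Omega$. The doubled balls cover this set. Summing the last two inequalities over the family and applying Lemma \ref{lemT}, we obtain \eqref{flux}.

\noindent{\bf Step 3. Conclusion.} By Sard's theorem, almost every $\tau$ is a regular value. Apply \eqref{MS} on $\Sigma_\tau$ to $\varphi=\chi|\nabla w|^{1/2}$, where $\chi$ is a standard cutoff, and integrate in $\tau$. By \eqref{SZ}, the coarea formula and \eqref{curv},
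$$\int_\RR\|\nabla w\|_{L^p(\Sigma_\tau\cap B_R)}\,d\tau\le Ct^{-N}q^2R^{n-2}.$$
Since $\frac2{n-1}+\frac1p=1$, the coarea formula, H\"older's inequality and \eqref{flux} yield
$$\int_\Omega|\nabla w|^{\frac{2n}{n-1}}dx\le\int_\RR\Big(\int_{\Sigma_\tau\cap\Omega}|\nabla w|\Big)^{\frac2{n-1}}\|\nabla w\|_{L^p(\Sigma_\tau\cap B_R)}\,d\tau\le Ct^{-N}q^{\frac{2n}{n-1}}R^n.$$
On $B_R\setminus\Omega$ we have $|\nabla w|\le tQ$, and $\|Q\|_R\le C\EE(R)$. Combining these facts with \eqref{moll} and H\"older's inequality, we get
$$\|\nabla u_i\|_{L^2(D)}\le C\Big[t^\gamma+t+t^{-N}\big(|D|/R^n\big)^{\frac1{2n}}\Big]\EE(R).$$
It remains to take $t$ equal to a small positive power of $|D|/|B_R|$.
\end{proof}

We can now prove \eqref{key}.

\begin{thm}\label{thmkey}
There is $\sigma\in(0,1]$ such that
\begin{equation}\label{mod}
\|\delta_y\nabla u\|_R\le C(|y|/R)^\sigma\EE(R)\qquad\text{for }R\ge1\text{ and }|y|\le R.
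\end{equation}
If \eqref{B} holds as well, then
\begin{equation}\label{vanish}
R_k^{2-n}\int_{B_{2R_k}(x_0)}|\nabla u|^2\,dx\to0\qquad\text{for every }x_0\in\RR^n.
\end{equation}
\end{thm}

\begin{proof}
We may assume that $y\ne0$ and $\EE(R)>0$. Put
$$v=\delta_yu_i,\qquad K=(R/|y|)^{1/2},\qquad\lambda=K|y|R^{-n/2}\EE(R),$$
and let $T$ be the truncation at the levels $\pm\lambda$. For $z\in B_1$, let $D_z$ be the set of $x\in B_R(x_0)$ such that $|v(x)|>\lambda$ or $|v(x+z)|>\lambda$. Since $\|v\|_R\le|y|\EE(R)$, we have $|D_z|\le2K^{-2}R^n$.

On $B_R(x_0)\setminus D_z$ we have $\delta_z(T(v))=\delta_zv$. So Lemma \ref{lemT} gives
$$\int_{B_1}\int_{B_R(x_0)\setminus D_z}|\delta_zv|^2\,dxdz\le C\lambda\Phi(R)=CK^{-1}\EE(R)^2.$$
On $D_z$ we use
$$|\delta_zv(x)|^2\le2\int_0^1\big(|\nabla u(x+sz)|^2+|\nabla u(x+y+sz)|^2\big)\,ds$$
and apply \eqref{equi} to translates of $D_z$. Altogether, $\mathcal N_R(v)^2\le C(K^{-1}+K^{-4\nu})\EE(R)^2$. Now \eqref{mod} follows from \eqref{interp}, with $t$ a small positive power of $|y|/R$.

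By \eqref{energy} and \eqref{mod}, the gradients of $U_k=u(R_k\,\cdot)$ are bounded in $L^2_{loc}$ and satisfy $\|\delta_y\nabla U_k\|_{L^2(B_3)}\le C|y|^\sigma$ for $|y|\le1$. They are therefore precompact in $L^2(B_3)$. By \eqref{B} they tend to zero weakly, hence strongly. This gives \eqref{vanish}.
\end{proof}

\section{Liouville theorems up to dimension ten}\label{secL}

We begin with the form that stability takes along dilations. Let $\eta\in C_c^\infty(\RR^n)$ and $X(x)=\eta(x)x$. For a symmetric matrix $A$ and $p\in\RR^n$, define
\begin{equation}\label{QA}
\QQ_A(x,p):=(x\cdot p)^2A\nabla\eta\cdot\nabla\eta+4\eta\,(x\cdot p)\,Ap\cdot\nabla\eta-\big[(n-2)\eta^2+2\eta\,x\cdot\nabla\eta\big]Ap\cdot p.
\end{equation}
This is linear in $A$. For $z\in\RR^n$ and $v\in C^1$, let $\pi(x)=\eta(x)\eta(x+z)$ and define
\begin{align*}
V_z&:=(n-1)\pi z+(x\cdot\nabla\pi)z-(z\cdot\nabla\pi)x,\\
\II_z(v)&:=\big(\delta_zX\cdot\nabla v(x)\big)\big(\delta_zX\cdot\nabla v(x+z)\big)-\delta_zv\;V_z\cdot\nabla v(x).
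\end{align*}
The terms of first order in $z$ of $\delta_zX$ and $V_z$ are
$$Y_z^0=(z\cdot\nabla\eta)x+\eta z,\qquad V_z^0=(n-1)\eta^2z+2\eta(x\cdot\nabla\eta)z-2\eta(z\cdot\nabla\eta)x.$$
Expanding the products, we see that
\begin{equation}\label{inf}
(Y_z^0\cdot p)^2-(z\cdot p)(V_z^0\cdot p)=\QQ_{z\otimes z}(x,p).
\end{equation}

\begin{lemma}\label{lemdil}
For every $\eta\in C_c^\infty(\RR^n)$,
\begin{equation}\label{dil}
0\le\sum_{i=1}^m\Big[\int\QQ_{a_i}(x,\nabla u_i)\,dx+\frac12\iint\II_z(u_i)\,dx\,\mu_i(dz)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be smooth with bounded derivatives. For an operator $\Lambda$ put
$$C_\Lambda(v):=\int(X\cdot\nabla v)\big[\Lambda(X\cdot\nabla v)-X\cdot\Lambda\nabla v\big]\,dx.$$
Consider first $\Lambda v=2v-v(\cdot+z)-v(\cdot-z)$. Write $Y=\delta_zX$, $p=\nabla v(x)$ and $p'=\nabla v(x+z)$. Changing $x$ to $x+z$ in the term that contains $x-z$, we find
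$$C_\Lambda(v)=\int\big[((X+Y)\cdot p')(Y\cdot p)-(X\cdot p)(Y\cdot p')\big]dx=\int\big[(Y\cdot p)(Y\cdot p')+W\cdot p'\big]dx,$$
where
$$W=(Y\cdot p)X-(X\cdot p)Y=\pi\,\big[(z\cdot p)x-(x\cdot p)z\big].$$
Since $W\cdot p=0$, we have $W\cdot p'=W\cdot\nabla\delta_zv$. The second derivatives of $v$ cancel in the divergence of $W$, and $\operatorname{div}W=V_z\cdot p$. Integration by parts therefore gives $C_\Lambda(v)=\int\II_z(v)\,dx$.

Replace $z$ by $\epsilon z$, divide by $\epsilon^2$ and let $\epsilon\to0$. By \eqref{inf}, $C_\Lambda(v)=\int\QQ_{z\otimes z}(x,\nabla v)\,dx$ for $\Lambda=-(z\cdot\nabla)^2$. By linearity, $C_{L_i}(v)$ equals the $i$-th bracket in \eqref{dil}, with $v$ in place of $u_i$.

Finally, take $v_i=\rho_t*u_i$ and $\zeta_i=X\cdot\nabla v_i$ in \eqref{stab}. As $t\to0$,
$$L_i\nabla v_i-\sum_j\partial_jH_i(u)\nabla v_j=\rho_t*\sum_j\partial_jH_i(u)\nabla u_j-\sum_j\partial_jH_i(u)\nabla v_j\longrightarrow0$$
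locally uniformly. Hence $\liminf_{t\to0}\sum_iC_{L_i}(v_i)\ge0$. Since $\nabla v_i\to\nabla u_i$ uniformly and $\int|\II_z(v_i)|\,dx\le C_\eta|z|^2$, we may pass to the limit.
\end{proof}

\begin{thm}\label{thmcore}
Let $n\le10$, and assume \eqref{L3}, \eqref{F} and \eqref{B}. Then $u$ is constant.
\end{thm}

\begin{proof}
By Proposition \ref{propE} we may assume that $n\ge4$. For $k\ge1$ set
\begin{align*}
e_k&:=2^{k(2-n)}\EE(2^k)^2,\\
\varepsilon_k&:=\sum_i\int|z|^2\min\Big\{\frac{|z|}{2^k},\frac{2^k}{|z|}\Big\}^\sigma\mu_i(dz)+\sum_i\big|\widehat A_i(2^{k-1})-\widehat A_1(2^{k-1})\big|.
\end{align*}
The sequence $(e_k)$ is bounded by \eqref{energy}, and $\sum_k\varepsilon_k<\infty$ by \eqref{L1} and \eqref{L3}. We shall prove that, for all large $j$,
\begin{equation}\label{rec}
e_j\le C\sum_{k\ge j}\varepsilon_ke_k,
\end{equation}
with $C$ independent of $j$. This suffices. Indeed, choose $j_0$ so large that $C\sum_{k\ge j_0}\varepsilon_k\le\frac12$. Then $\sup_{j\ge j_0}e_j\le\frac12\sup_{j\ge j_0}e_j$, and so $\nabla u\equiv0$.

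\noindent{\bf Step 1. The test function.} Place the origin at an arbitrary point. Let $j$ be so large that $A_i(2^{j-1})\ge\frac12A_i$ for all $i$. Put
$$r=2^j,\qquad\langle x\rangle=(r^2+|x|^2)^{1/2},\qquad\Gamma_k=\{x:\ 2^k\le\langle x\rangle<2^{k+1}\}.$$
The sets $\Gamma_k$, $k\ge j$, form a partition of $\RR^n$. Choose $0\le\phi\in C_c^\infty((\frac12,2))$ with $\sum_{k\in\mathbb Z}\phi(2^{-k}s)=1$ for $s>0$. For $R\ge r$ define
$$\mathbf B(x)=\sum_{k\ge j}\phi(2^{-k}\langle x\rangle)A_1(2^k)^{-1},\qquad\eta(x)=\big(r^2+\mathbf B(x)x\cdot x\big)^{-\frac{n-2}4}\chi_0(x/R).$$
Then, uniformly in $r$ and $R$,
\begin{equation}\label{etab}
|D^l\eta|\le C\langle x\rangle^{1-\frac n2-l},\qquad l=0,1,2.
\end{equation}
For $x\in\Gamma_k$, we call a jump $z$ \emph{short} if $|z|\le2^{k-1}$, and \emph{long} otherwise. For fixed $i$ we write
$$p=\nabla u_i(x),\qquad p'=\nabla u_i(x+z),\qquad\bar p=\int_0^1\nabla u_i(x+\tau z)\,d\tau,$$
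so that $\delta_zu_i=z\cdot\bar p$.

\noindent{\bf Step 2. Long jumps.} Let $s$ and $S$ be the smaller and the larger of $\langle x\rangle$ and $\langle x+z\rangle$. For a long jump, $s\le4|z|$ and $S\ge|z|/2$. Since $n\ge4$, \eqref{etab} gives
$$|\delta_zX|^2\le Cs^{4-n}\le Cs^{3-n}|z|,\qquad|\pi|+s|\nabla\pi|\le C(sS)^{1-\frac n2}\le Cs^{3-n}|z|^{-1}.$$
The vector $(x\cdot\nabla\pi)z-(z\cdot\nabla\pi)x$ does not change if the two explicit factors $x$ are replaced by $x+z$. So its length is at most $2s|z||\nabla\pi|$. Hence $|V_z|\le Cs^{3-n}$, and
$$|\II_z(u_i)|\le Cs^{3-n}|z|\,|p|\,(|p'|+|\bar p|).$$
For fixed $z$ and $l\ge j$, the points $x$ with $2^l\le s<2^{l+1}$ lie in two balls of radius $2^{l+1}$. The long jumps therefore contribute to \eqref{dil} at most
$$C\sum_i\sum_{l\ge j}e_l\int_{|z|\ge2^{l-2}}2^l|z|\,\mu_i(dz)\le C\sum_{l\ge j}\varepsilon_le_l.$$

\noindent{\bf Step 3. Short jumps.} Let $x\in\Gamma_k$, $s=2^k$ and $|z|\le s/2$. Then $\langle\cdot\rangle$ is comparable to $s$ on the segment $[x,x+z]$. By \eqref{etab},
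\begin{align*}
|Y_z^0|&\le Cs^{1-\frac n2}|z|,&|\delta_zX-Y_z^0|&\le Cs^{-\frac n2}|z|^2,\\
|V_z^0|&\le Cs^{2-n}|z|,&|V_z-V_z^0|&\le Cs^{1-n}|z|^2.
\end{align*}
Together with \eqref{inf}, this gives
$$\big|\II_z(u_i)-\QQ_{z\otimes z}(x,p)\big|\le Cs^{2-n}|z|^2|p|\Big(|p'-p|+|\bar p-p|+\frac{|z|}s|p|\Big).$$
By \eqref{mod}, the integral of the right-hand side over $\Gamma_k$ is at most $Ce_k|z|^2(|z|/s)^\sigma$. Integrate in $z$ and use Step 2. Then \eqref{dil} becomes
\begin{equation}\label{local}
0\le\sum_i\sum_{k\ge j}\int_{\Gamma_k}\QQ_{A_i(2^{k-1})}(x,\nabla u_i)\,dx+C\sum_{k\ge j}\varepsilon_ke_k.
\end{equation}

\noindent{\bf Step 4. The main term.} Fix $k\ge j$, and put
$$A=A_1(2^{k-1}),\qquad\varrho^2=A^{-1}x\cdot x,\qquad\eta_A=(r^2+\varrho^2)^{-\frac{n-2}4},\qquad\beta=\frac{n-2}2\,\frac{\varrho^2}{r^2+\varrho^2}.$$
Then $\nabla\eta_A=-\beta\eta_A\varrho^{-2}A^{-1}x$. With $\eta_A$ in place of $\eta$, the form \eqref{QA} equals
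$$\eta_A^2\Big[\beta(\beta-4)\frac{(x\cdot p)^2}{\varrho^2}-\frac{(n-2)r^2}{r^2+\varrho^2}\,Ap\cdot p\Big].$$
Since $n\le10$, we have $0\le\beta\le4$. So this expression is at most $-cr^2\langle x\rangle^{-n}|p|^2$.

On $\Gamma_k$ only the indices $k$ and $k+1$ occur in $\mathbf B$, and $|A_1(2^{k+1})-A|\le C\varepsilon_k$. Thus $|\mathbf B-A^{-1}|+\langle x\rangle|\nabla\mathbf B|\le C\varepsilon_k$ there, and
$$|\eta-\eta_A|+\langle x\rangle|\nabla\eta-\nabla\eta_A|\le C\varepsilon_k\langle x\rangle^{1-\frac n2}\quad\text{on }\Gamma_k\cap B_R.$$
Also, by the definition of $\varepsilon_k$, we have $|A_i(2^{k-1})-d_{ik}A|\le C\varepsilon_k$ for some numbers $c\le d_{ik}\le C$. It follows that
$$\QQ_{A_i(2^{k-1})}(x,p)\le\big(-cr^2\langle x\rangle^{-n}+C\varepsilon_k\langle x\rangle^{2-n}\big)|p|^2\quad\text{on }\Gamma_k\cap B_R.$$
On $B_{2R}\setminus B_R$ the form is at most $CR^{2-n}|p|^2$, and outside $B_{2R}$ it vanishes. Inserting these bounds in \eqref{local}, we obtain
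$$r^{2-n}\int_{B_r}|\nabla u|^2\,dx\le CR^{2-n}\int_{B_{2R}}|\nabla u|^2\,dx+C\sum_{k\ge j}\varepsilon_ke_k.$$
Let $R\to\infty$ along the sequence in \eqref{vanish}, and then take the supremum over the choice of origin. This proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmS}]
Combine Proposition \ref{propsign} and Theorem \ref{thmcore}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If no sequence of translates of $u$ converged to a layer, then $u$ would be constant by Proposition \ref{propadm} and Theorem \ref{thmcore}. So let $v=g(e\cdot x)$, $|e|=1$, be such a layer, with $g$ nondecreasing and $c_\pm=g(\pm\infty)$. The constants $c_\pm$ are limits of translates of $v$, so $f(c_\pm)=0$.

Write $\rho_t*v=g_t(e\cdot x)$. For every $h\in\RR$,
$$\int_\RR[2g_t(s)-g_t(s+h)-g_t(s-h)]\,g_t'(s)\,ds=\frac12\int_\RR\big[(\delta_hg_t)^2\big]'\,ds=0,$$
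and likewise $\int g_t''g_t'=0$. Hence $\int_\RR L(\rho_t*v)(se)\,g_t'(s)\,ds=0$. As $t\to0$, we have $L(\rho_t*v)\to f(v)$ uniformly and $g_t'\to g'$ in $L^1(\RR)$. Therefore $\int_{c_-}^{c_+}f=\int_\RR f(g)g'\,ds=0$.
\end{proof}

\section{Stable solutions in dimensions eleven and higher}\label{secX}

In this section $n\ge11$, $L$ is rotation invariant, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Multiplying $L$ by a constant, we assume that $A=\mathrm{Id}$. For $\lambda>0$ define $L^\lambda$ by $L[\varphi(\lambda\,\cdot)]=\lambda^2(L^\lambda\varphi)(\lambda\,\cdot)$. Its jump measure $\mu^\lambda$ satisfies
$$\omega(\lambda):=\int|z|^2\min\{1,|z|\}\,\mu^\lambda(dz)=\int|z|^2\min\{1,\lambda|z|\}\,\mu(dz)\longrightarrow0\quad\text{as }\lambda\to0.$$

\begin{lemma}\label{lemapp}
Let $0<b<n-1$, and suppose that $|D^l\varphi|\le C\langle x\rangle^{-b-l}$ for $0\le l\le3$. Then
$$|L^\lambda\varphi+\Delta\varphi|\le C\omega(\lambda)\langle x\rangle^{-b-2}.$$
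\end{lemma}

\begin{proof}
Let $s=\langle x\rangle$. By Taylor's formula, the local part and the jumps with $|z|\le s/2$ give $-\Delta\varphi(x)$, up to an error $C\omega(\lambda)s^{-b-2}$. The other jumps have total mass at most $C\omega(\lambda)s^{-2}$. If a sphere has radius at least $s/2$, the proportion of it lying in $B_\varrho$ is at most $C(\varrho/s)^{n-1}$. Since $b<n-1$, the mean of $|\varphi|$ over such a sphere is at most $Cs^{-b}$. The rotation invariance of $\mu^\lambda$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We start from a radial profile of the type used for the Laplacian in \cite{cc}. Let $U=\langle x\rangle^{-1/4}$ and $t=\langle x\rangle^{-2}=U^8$. Then $-\Delta U=f_0(U)$, where
$$f_0(U)=\tfrac14\big(n-\tfrac94\big)U^9+\tfrac9{16}U^{17}.$$
For $n\ge11$,
\begin{equation}\label{hardy}
|x|^2f_0'(U)=\tfrac94(1-t)\big(n-\tfrac94+\tfrac{17}4t\big)\le\tfrac94\big(n-\tfrac94\big)<\tfrac{(n-2)^2}4.
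\end{equation}

The function $h=L^\lambda U$ is smooth and radial. Apply Lemma \ref{lemapp} to $U$, to $\nabla U$ for $|x|\ge1$, and to $D^2U$ for $|x|\le1$. This gives, uniformly in $x$ as $\lambda\to0$,
$$h=(1+o(1))f_0(U),\qquad\frac{\partial_rh}{\partial_rU}=(1+o(1))f_0'(U).$$
The quotient extends continuously to the origin. For small $\lambda$, the relation $f(U)=h$ thus defines a positive function $f\in C^1((0,1])$, and both $f$ and $f'$ tend to $0$ at $0$. Extend $f$ to a nonnegative function in $C^1(\RR)$. Then $L^\lambda U=f(U)$. By \eqref{hardy}, there are $\vartheta<1$ and $C_0$, independent of small $\lambda$, such that
$$0\le f'(U)\le\min\Big\{C_0,\ \vartheta\frac{(n-2)^2}{4|x|^2}\Big\}.$$

It remains to check stability. Fix $\epsilon>0$ with $(1+\epsilon)\vartheta<1$. Split a test function $\zeta$ into its frequencies below and above $K$, and apply Hardy's inequality to the first part. With the unitary Fourier transform, this gives
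\begin{equation}\label{split}
\int f'(U)\zeta^2\,dx\le(1+\epsilon)\vartheta\int_{|\xi|\le K}|\xi|^2|\hat\zeta|^2\,d\xi+(1+\epsilon^{-1})C_0\int_{|\xi|>K}|\hat\zeta|^2\,d\xi.
\end{equation}
The symbol of $L^\lambda$ is $\lambda^{-2}\psi(\lambda\xi)$, and $\psi(\xi)/|\xi|^2\to1$ as $\xi\to0$. The zeros of $\psi$ form a subgroup of $\RR^n$, which is trivial by \eqref{L2}. Hence $\psi(\xi)\ge c\min\{|\xi|^2,1\}$.

Choose $K$ with $cK^2\ge(1+\epsilon^{-1})C_0$, and then take $\lambda$ small. The right-hand side of \eqref{split} is then at most $\int\zeta L^\lambda\zeta\,dx$. Therefore $u=U(\lambda\,\cdot)$ is a nonconstant bounded stable solution of $Lu=\lambda^2f(u)$.
\end{proof}

\end{document}
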